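\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zp}{\Z/p\Z}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\title{The $3k-4$ conjecture in $\Zp$ for doubling at most $3-\varepsilon$, and $m$-sum-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
According to the $3k-4$ conjecture, a nonempty set $A\subseteq\Zp$ with $2A\ne\Zp$ and $|2A|=2|A|+r\le\min\{3|A|-4,\,p-r-4\}$ lies in an arithmetic progression of length at most $|A|+r+1$. Without a further restriction on the density, Serra and Z\'emor proved this for $r\le 0.0001|A|$ and large $p$, and Grynkiewicz raised the constant to $0.01$. For large $p$ we prove it with any constant smaller than $1$, keeping the exact condition $|2A|\le p-r-4$. This settles the conjecture for all sets of density at least $1/4+\varepsilon$ modulo a large prime. We also give three criteria that are valid for every prime and allow $|2A|$ to be as large as $3|A|-5$. The proofs deform the group algebra of $\Zp$ into a field extension with Galois group $S_p$. As an application, the largest density of a set with no solution to $x+y=mz$, maximized over $m\ne0,\pm1$, is shown to be $1/4+o(1)$. Finally, we show that the known lower bound $1/8$ for large $m$ is not asymptotically optimal.
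\end{abstract}

\subjclass[2020]{11P70, 11B13, 14N05}
\maketitle

\section{Introduction}

For subsets $A,B$ of an abelian group, we write $A+B=\{a+b:a\in A,\,b\in B\}$, $2A=A+A$ and $m\cdot A=\{ma:a\in A\}$. The complement of $A$ is denoted by $\overline A$.

Few inverse theorems of additive number theory give an exact answer. The best known among them is Freiman's $3k-4$ Theorem. We use it in the following form, which includes later work of Lev and Smeliansky, Stanchescu, and Bardaji and Grynkiewicz (see \cite[Theorem 2.2]{CGG} or \cite[Chapter 7]{Gr}).

\begin{theorem}\label{thm:Z}
Let $A,B\subseteq\Z$ be finite and nonempty, with $|A+B|=|A|+|B|+r$ and $r\le\min\{|A|,|B|\}-4$. Let $g$ be the greatest common divisor of the differences of elements of $A+B$. Then there are progressions $P_A\supseteq A$ and $P_{A+B}\subseteq A+B$ of difference $g$ with $|P_A|\le|A|+r+1$ and $|P_{A+B}|\ge|A|+|B|-1$.
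\end{theorem}

Modulo a prime one must also keep the sumset from being too close to the whole group. The expected statement is the following \cite[Conjecture 19.2]{Gr}, \cite[Conjecture 1.2]{CGG}.

\begin{conjecture}\label{conj}
Let $p$ be prime and let $A\subseteq\Zp$ be nonempty, with $2A\ne\Zp$ and $|2A|=2|A|+r\le\min\{3|A|-4,\,p-r-4\}$. Then there are progressions $P_A\supseteq A$ and $P_{2A}\subseteq2A$ of equal difference with $|P_A|\le|A|+r+1$ and $|P_{2A}|\ge2|A|-1$.
\end{conjecture}

Work on this conjecture has traded the doubling constant against the density. Freiman \cite{Fr} handled doubling $2.4$ for $|A|<p/35$, and R{\o}dseth \cite{Ro} extended this to $|A|<p/10.7$. Larger doubling constants were reached at much smaller densities in \cite{CSS,LS}, and Green and Ruzsa \cite{GR} obtained the full range $|2A|\le3|A|-4$ for $|A|<p/10^{215}$. At the other end, Serra and Z\'emor \cite{SZ} kept the conjectured density condition and proved the conjecture for large $p$ and $r<0.0001|A|$. Candela, Gonz\'alez-S\'anchez and Grynkiewicz \cite{CGG} raised this constant to $0.1368$ under the extra assumption $|2A|\le3p/4$. Grynkiewicz \cite{Gr24} later reached $0.01$ without such an assumption.

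Our main result replaces the Serra--Z\'emor constant by any constant below $1$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $p_0$ such that Conjecture \ref{conj} holds whenever $p>p_0$ and $r\le(1-\varepsilon)|A|$.
\end{theorem}

An interval together with one distant point shows that no constant above $1$ is possible, even in $\Z$. The hypothesis $|2A|\le p-r-4$ forces $r<p/2-|A|$, so for dense sets the restriction on $r$ holds automatically.

\begin{corollary}\label{cor:dense}
For every $\varepsilon>0$ and every sufficiently large prime $p$, Conjecture \ref{conj} holds for all sets with $|A|\ge(\frac14+\varepsilon)p$.
\end{corollary}

We do not prove the whole conjecture. Besides small primes, the case left open is that of sets with $r=(1-o(1))|A|$ and density between $10^{-215}$ and $1/4+o(1)$. The next theorem gives information there too, since it holds for every prime and goes up to $3|A|-5$.

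\begin{theorem}\label{thm:allp}
Let $p$ be prime and let $A\subseteq\Zp$ satisfy $|2A|=2|A|+r$, where
\begin{equation}\label{eq:range}
r\ge-1\quad\text{and}\quad 2|A|+r\le\min\{3|A|-5,\ p-r-3\}.
\end{equation}
Then the conclusion of Conjecture \ref{conj} holds in each of the following cases.
\begin{enumerate}[\upshape(i)]
\item For some $g\ne0$, the number $r'=|2A+\{0,g\}|-2|A|$ also satisfies \eqref{eq:range} in place of $r$.
\item The set $A$ lies in a progression of length at most $|A|+p/4$.
\item For some $g\neq0$, the set $A\setminus(A-g)$ lies in a progression, of any difference, of length at most $(p+1)/2$.
\end{enumerate}
\end{theorem}

By Dirichlet's approximation theorem, (iii) covers every union of fewer than $\log_4p$ progressions with a common difference.

A set is \emph{$m$-sum-free} if it contains no solution to $x+y=mz$. Let $d_m(\Zp)$ be the largest density of such a set in $\Zp$. For fixed $m\ge3$ this has a limit $d_m$ as $p\to\infty$ \cite{CS}. It is shown in \cite{CGG} that $d_m(\Zp)\le1/3.1955+o(1)$ uniformly for $m\in[2,p-2]$. We find the best constant in this statement.

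\begin{theorem}\label{thm:ub}
As $p\to\infty$ through the primes, $\max_{2\le m\le p-2}d_m(\Zp)\to\frac14$. In particular, $d_m\le\frac14$ for all $m\ge3$.
\end{theorem}

Equivalently, $1/4$ is the exact density above which a set $A\subseteq\mathbb F_p\setminus\{0\}$ must satisfy $\frac{A+A}{A}\supseteq\mathbb F_p\setminus\{0,\pm1\}$. In the other direction, a construction in \cite{CGG}, based on an idea of Schoen, gives $d_m\ge1/8$ for $m\ge7$, and its density tends to $1/8$ as $m\to\infty$. This limit can be exceeded.

\begin{theorem}\label{thm:lb}
We have $\liminf_{m\to\infty}d_m\ge\frac18+\frac5{20736}$.
\end{theorem}

Our method replaces sets by vector spaces, in the spirit of \cite{HLX,BSZ,CZ}. A set $A$ spans a subspace $V$ of $\C[x]/(x^p-1)$, and $2A$ spans its square $V^2$. We perturb $x^p-1$ to a polynomial with Galois group $S_p$, while controlling $\dim V^2$. The extra symmetry lets us construct an algebraic curve of small degree, and in the limit this curve gives a progression covering $A$.

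Section \ref{sec:alg} contains the algebraic part of the argument. In Section \ref{sec:main} we prove Theorems \ref{thm:allp} and \ref{thm:main}. Section \ref{sec:msf} treats $m$-sum-free sets: Theorem \ref{thm:lb} is proved in Subsection \ref{sub:lb}, and Theorem \ref{thm:ub} in Subsection \ref{sub:ub}.

\section{Subspaces with small square in symmetric field extensions}\label{sec:alg}

Throughout this section, $L/F$ is a field extension of degree $d$ and characteristic $0$ whose Galois closure $K$ has group $S_d$. For $F$-subspaces $V,V_1\subseteq L$, we write $VV_1$ for the span of the products, and $V^2=VV$.

Let $\Gamma$ be the set of the $d$ embeddings of $L$ in $K$ over $F$, and identify $L\otimes_FK$ with $K^\Gamma$. The Galois group acts by $(\sigma f)(\sigma P)=\sigma(f(P))$ and preserves $V_K:=V\otimes_FK$. The rank of the restriction map $V_K\to K^Z$ therefore depends only on the size of $Z\subseteq\Gamma$, so
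\begin{equation}\label{eq:unif}
\dim V_K|_Z=\min\{|Z|,\dim V\}.
\end{equation}
If $\dim V=n+1$ with $n\geq 1$, a basis of $V$ embeds $\Gamma$ in $\PP^n$. The quadrics through $\Gamma$ are spanned by the \emph{relations} $\sum_sv_sv_s'=0$ with $v_s,v_s'\in V$. Let $\mathcal Q(V)$ be the intersection of these quadrics.

\begin{proposition}\label{prop:curve}
Let $V,V_1\subseteq L$ be subspaces with $\dim V=n+1$ and $\dim V_1=n_1\ge n$. Let $h,h_1\in[0,n-3]$ be integers such that
\[
\dim V^2\le2n+1+h,\qquad\dim VV_1\le n+n_1+h_1,\qquad d\ge n+n_1+2h_1+2.
\]
Then, over $\overline F$, exactly one irreducible component of $\mathcal Q(V)$ meets $\Gamma$, and it is a curve of degree at most $n+h$.
\end{proposition}

For $V_1=V$ and $h_1=h$, this is the Eisenbud--Harris conjecture for points in symmetric position, as formulated by Petrakiev \cite{Pe}. There the case $h=0$ is Castelnuovo's lemma, the case $h=1$ is due to Fano and to Eisenbud and Harris \cite{EH}, and the cases $h=2,3$ are proved in \cite{Pe}. We shall need the freedom to choose $V_1\neq V$.

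The proof rests on the following lemma, whose inductive step resembles the transforms of Dyson and Kemperman. Given linear forms $f\mapsto f(j)$ on a space $Y$, we write $Y(-j)=\{f\in Y:f(j)=0\}$.

\begin{lemma}\label{lem:key}
Let $I$ be a finite set and let $Y,Y'$ be finite-dimensional spaces over a field $K$. Suppose that each of them carries linear forms $f\mapsto f(j)$ for $j\in I$, and let $T_{jl}=T_{lj}$, for $j,l\in I$, be bilinear forms on $Y\times Y'$. Suppose that $\Sym(I)$ acts on $K$ by automorphisms and on $Y,Y'$ semilinearly, with
\[
(\sigma f)(\sigma j)=\sigma(f(j)),\quad(\sigma w)(\sigma j)=\sigma(w(j)),\quad T_{\sigma j,\sigma l}(\sigma f,\sigma w)=\sigma(T_{jl}(f,w)).
\]
Let $\mu,\mu'$ be the ranks of the maps $Y\to K^I$ and $Y'\to K^I$. Let $R$ be the rank of the form $\mathcal T=\sum_{j,l}T_{jl}(f_j,w_l)$ on $\bigoplus_jY(-j)\times\bigoplus_lY'(-l)$. Assume that
\begin{equation}\label{eq:inv}
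\min\{\mu,\mu'\}\ge R+2,\qquad\max\{\mu,\mu'\}\ge R+3,\qquad\mu+\mu'\ge|I|+R+1.
\end{equation}
Then there are $P\in I$, $f\in Y$ and $w\in Y'$ such that $f(P)w(P)\ne0$, $f(l)w(l)=0$ for all $l\ne P$, and $T_{jl}(f,w)=0$ for all distinct $j,l\in I\setminus\{P\}$.
\end{lemma}

\begin{proof}
By symmetry, any $\mu$ of the linear forms on $Y$ are independent, and so are any $\mu'$ of those on $Y'$. We use induction on $R$.

Suppose $R=0$, and fix $P\in I$. By \eqref{eq:inv} we can split $I\setminus\{P\}$ into two parts, of sizes at most $\mu-1$ and $\mu'-1$. Choose $f$ vanishing on the first part and $w$ vanishing on the second, with $f(P)=w(P)=1$. Let $j,l\ne P$ be distinct. The form $T_{jl}$ vanishes on $Y(-j)\times Y'(-l)$ and on $Y(-l)\times Y'(-j)$. This gives $T_{jl}(f,w)=0$ if $j$ and $l$ lie in different parts. If they lie in the same part, use in addition that $Y'=Y'(-j)+Y'(-l)$ and $Y=Y(-j)+Y(-l)$.

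Now suppose $R>0$, and fix $j\in I$. Put
\[
Y_j=\{f\in Y(-j):T_{jl}(f,Y'(-l))=0\text{ for all }l\in I\},
\]
and define $Y_j'\subseteq Y'(-j)$ in the same way. Let $\delta$ and $\delta'$ be their codimensions in $Y(-j)$ and $Y'(-j)$. These are the ranks of $\mathcal T$ restricted to the $j$-th summand on the left and on the right. They do not depend on $j$, so $1\le\delta,\delta'\le R$. Exchanging $Y$ and $Y'$ if necessary, we may assume that either $\delta<\delta'$, or $\delta=\delta'$ and $\mu\ge\mu'$.

The image of $Y_j'$ in $K^I$ has dimension at least $\mu'-1-\delta'\ge1$, and $Y_j'$ is stable under the permutations fixing $j$. Hence $Y'=Y'(-l)+Y_j'$ for every $l\ne j$. It follows that
\begin{equation}\label{eq:van}
T_{jl}(f,w)=0\quad\text{whenever }f\in Y_j,\ w\in Y',\ l\ne j\text{ and }f(l)w(l)=0.
\end{equation}
Indeed, if $w(l)=0$ this is the definition of $Y_j$. If $f(l)=0$, then $T_{jl}(f,\cdot)$ vanishes on $Y_j'$ as well as on $Y'(-l)$.

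Consider the smaller system $(I\setminus\{j\},Y_j,Y')$, with parameters $\mu_1,\mu_1',R_1$. By \eqref{eq:van}, the space $\bigoplus_{l\ne j}Y_j(-l)$ is $\mathcal T$-orthogonal to the $j$-th summand on the right. Therefore
\[
R_1\le R-\delta',\qquad\mu_1\ge\mu-1-\delta,\qquad\mu_1'=\min\{\mu',|I|-1\}.
\]
We check \eqref{eq:inv} for this system. Our choice of side gives $\mu_1-R_1\ge\mu-R-1+\delta'-\delta\ge2$. Since $\delta'\ge1$ and $|I|\ge R+3$, we have $\mu_1'-R_1\ge3$. The quantity $\mu+\mu'-|I|-R$ does not decrease if $\mu'<|I|$, and otherwise its new value is $\mu_1-R_1\ge2$.

The induction hypothesis now provides $P$, $f\in Y_j$ and $w$. The remaining conditions, those involving $j$, follow from $f(j)=0$ and \eqref{eq:van}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Fix $Z\subseteq\Gamma$ with $|Z|=n$, and fix $P_0\in\Gamma\setminus Z$. By \eqref{eq:unif}, the space $V_K$ has a basis $u$, $e_j$ $(j\in Z)$ dual to evaluation at $P_0$ and at the points of $Z$. Moreover, $u$ vanishes exactly on $Z$. The group $\Sym(Z)$ fixes $u$ and permutes the $e_j$.

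An \emph{$N$-lift} is an $F$-linear map $V\to L[[t]]$, $v\mapsto\tilde v$, with $\tilde v\equiv v\bmod t$, such that:
\begin{enumerate}[\upshape(a)]
\item $\sum\tilde v_s\tilde v_s'\equiv0\bmod t^N$ for every relation $\sum v_sv_s'=0$;
\item after extending scalars to $K$, the component of $\tilde u\in K[[t]]^\Gamma$ at each point of $Z$ has order exactly $1$.
\end{enumerate}
By symmetry, it is enough to check (b) at one point of $Z$. A $1$-lift is given by $\tilde v=v+\lambda(v)t$, where $\lambda:V\to F$ is any linear form whose extension to $V_K$ is nonzero at $u$.

\subsection*{Step A} \emph{Every $N$-lift becomes an $(N+1)$-lift after a suitable change in the coefficient of $t^N$.}

\smallskip
For $\eta\in K((t))^\Gamma$, let $\Res\eta$ be the coefficient of $t^{N-1}$ in the sum of the components of $\eta$. Let $\tilde V$ be the lift of $V_K$. Put $Y=(V_1)_K$ if $N=1$, and $Y=\tilde V$ if $N\ge2$. Let $Y'$ consist of all $w\in K[t]^\Gamma$ of degree less than $N$ with $\Res(\tilde VYw)=0$. In both cases, an element of $\tilde VY$ is determined modulo $t^N$ by its reduction modulo $t$.

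We apply Lemma \ref{lem:key} with $I=Z$. Here $f(j)$ is the constant term of the component of $f$ at $j$, and
\[
T_{jl}(f,w)=\Res\big(\tilde e_j\tilde e_lfw/\tilde u\big).
\]

To bound $R$, write $\mathcal T=\Res(\eta\eta'/\tilde u)$, where $\eta=\sum\tilde e_jf_j$ and $\eta'=\sum\tilde e_lw_l$. The constant terms of $\eta$ and $\eta'$ vanish on $Z$. By (b), the quotient $\eta'/\tilde u$ has no pole, so $\mathcal T$ depends on $\eta$ only through $\eta\bmod t$. If $\eta\equiv\tilde uf\bmod t$ with $f\in Y$, then $\mathcal T=\Res(f\eta')=0$. Modulo $t$, vanishing on $Z$ imposes $n$ independent conditions on $\tilde VY$, and multiplication by $u$ is injective on $Y$, by \eqref{eq:unif} and $d-n\ge\dim Y$. Hence
\[
R\le\dim VV_1-n-n_1\le h_1\ \text{ if }N=1,\qquad R\le\dim V^2-2n-1\le h\ \text{ if }N\ge2.
\]

In both cases $\mu=n\ge R+3$. If $N=1$, then $Y'$ is defined over $F$ and has dimension at least $h_1+2$, so $\mu'\ge R+2$ by \eqref{eq:unif}. If $N\ge2$, then for each $P\in\Gamma$ the coefficient of $t^{N-1}$ at $P$ of an element $\eta\in\tilde V^2$ is a linear function of $\eta\bmod t$. Thus $Y'$ contains an element $1_P-t^{N-1}w_P$ with $w_P\in K^\Gamma$, and so $\mu'=n$. This proves \eqref{eq:inv}.

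Take $P,f,w$ from the lemma and set $\theta=fw/\tilde u$. At $P$, the series $\theta$ has a simple pole, with residue $\kappa\ne0$. It has no pole elsewhere. The symmetric form $\xi(v,v')=\Res(\theta\tilde v\tilde v')$ on $V_K$ satisfies $\xi(u,\cdot)=0$, and $\xi(e_j,e_l)=0$ for distinct $j,l\ne P$. Consequently
\[
\xi(v,v')=\sum_{j\in Z\setminus\{P\}}\xi(e_j,e_j)\,v(j)v'(j)+\kappa\big(v(P)\psi(v')+\psi(v)v'(P)\big)
\]
for a linear form $\psi$ on $V_K$ with $\psi(u)=0$.

Given a relation $\sum v_sv_s'=0$, let $q\in L$ be the coefficient of $t^N$ in $\sum\tilde v_s\tilde v_s'$. Computing $\sum\xi(v_s,v_s')$ from the definition and from the last formula, we get
\begin{equation}\label{eq:psi}
q(P)=\sum_s\big(v_s(P)\psi(v_s')+\psi(v_s)v_s'(P)\big).
\end{equation}
Identify $L$ with its image under $P$. Then the equations \eqref{eq:psi} form a linear system over $L$ in the unknown $\psi$. It is solvable over $K$, so it has a solution $\psi:V\to L$. The map $v\mapsto\tilde v-\psi(v)t^N$ then satisfies (a) modulo $t^{N+1}$.

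Condition (b) is unaffected if $N\ge2$. If $N=1$, it asks that $\psi(u)$ avoid one nonzero value. The solution found over $K$ avoids that value, and it is an affine combination of solutions over $L$, so one of these avoids it too. This completes Step A.

\subsection*{Step B} \emph{At each point of $\Gamma$, the scheme $\mathcal Q(V)$ is smooth of dimension $1$.}

\smallskip
By symmetry it is enough to consider $P\in Z$. Iterating Step A gives a formal arc in $\mathcal Q(V)$ through $P$, transverse to the hyperplane $u=0$. So the dimension at $P$ is at least $1$.

Let $j\in Z\setminus\{P\}$. The elements of $V_K^2$ that vanish on $Z$ form a space of dimension at most $h$ modulo $uV_K$. Hence the space of $f\in V_K(-j)$ with $e_jf\in uV_K$ has dimension at least $n-h\ge2$. It does not vanish identically on $Z\setminus\{j\}$, so by symmetry it contains an $f$ with $f(P)\ne0$. Write $e_jf=ug$. A tangent vector to $\mathcal Q(V)$ at $P$ is a linear form $\phi$ on $V_K(-P)$, and this quadric forces $\phi(e_j)f(P)=\phi(u)g(P)$. Thus $\phi$ is determined by $\phi(u)$, which proves Step B.

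\subsection*{Step C} \emph{The union $X$ of the components of $\mathcal Q(V)$ meeting $\Gamma$ is irreducible, and $\deg X\le n+h$.}

\smallskip
Each point of $\Gamma$ lies on a unique component. By symmetry, these $d$ curves are either all equal or all distinct. Let $E$ be the section of $X$ by the generic hyperplane $H$, and let $W$ be the space of functions on $E$ given by linear forms. The hyperplane $u=0$ meets $X$ transversally in the $n$ independent points of $Z$, so $\dim W=n$. Quadrics restrict on $X$ to a space of dimension $\dim V^2$, in which the multiples of the equation of $H$ form a subspace of dimension $n+1$. Hence $\dim W^2\le n+h<2n-1$.

Kneser's theorem for coordinatewise products \cite[Theorem 3.3]{MZ} states that $\dim W^2\ge2\dim W-\dim S$, where $S$ is the algebra of functions $s$ with $sW^2\subseteq W^2$. So $S$ consists of the functions constant on the blocks of a partition of $E$ with at least two blocks. Since $W^2$ has full support, there are at most $\dim W^2\le n+h$ blocks.

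This partition is invariant under the absolute Galois group of $F(H)$. The triples $(z,z',H)$ with $z\ne z'$ and $z,z'\in X\cap H$ form a projective bundle over the complement of the diagonal in $X\times X$. It follows that the Galois group is transitive on ordered pairs of distinct points of $E$ lying on the same component, and also on pairs lying on different components. The blocks are therefore either single points or the sections of the components. As $d>n+h$, there cannot be $d$ components. So $X$ is irreducible, the blocks are points, and $\deg X=|E|\le n+h$.
\end{proof}

\section{New cases of the $3k-4$ conjecture in $\Zp$}\label{sec:main}

Suppose that $A,B\subseteq\Zp$ lie in progressions of equal difference whose lengths add up to at most $p+1$. Then $A+B$ is Freiman isomorphic to a sumset of integers, and we call it \emph{rectifiable}. In view of Theorem \ref{thm:Z}, to prove the conclusion of Conjecture \ref{conj} for a set with $|2A|\le3|A|-4$, it suffices to cover $A$ by a progression of length at most $(p+1)/2$.

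\subsection{Results for every prime}\label{sub:allp}

Let $p$ be odd, and let $j,\nu$ be positive integers with $j\nu<p$. Put
\[
F=\C(\tau),\qquad L=F[x]\big/\big(x^p-(1+\tau x^j)^\nu\big).
\]
The element $y=\tau x^j$ satisfies $y^p/(1+y)^{j\nu}=\tau^p$. This rational function of $y$ has degree $p$, and outside $\{0,-1,\infty\}$ it has just one critical point, which is simple. Its monodromy group is thus transitive of prime degree and contains a transposition, so it is $S_p$. Since $S_p$ has no quotient of order $p$, the group does not change when we pass from $\C(\tau^p)$ to $\C(\tau)$. Hence $L=F(y)$ is a field to which Section \ref{sec:alg} applies, with $d=p$.

\begin{lemma}\label{lem:spec}
Let $A$ be a set of $n+1$ integers that are distinct modulo $p$. Let $V\subseteq L$ be spanned by elements $y_a=x^a(1+\tau x^j)^{\phi(a)}$, $a\in A$, where $\phi(a)\in\Z$. If $V$ satisfies the hypotheses of Proposition \ref{prop:curve}, then $A\bmod p$ lies in a progression of length at most $|A|+h$.
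\end{lemma}

\begin{proof}
The $y_a$ are linearly independent, as one sees at $\tau=0$. Use them as coordinates on $\PP^n$. The curve given by Proposition \ref{prop:curve} is unique, so it is defined over $F$. Let $X_0$ be the fibre at $\tau=0$ of its closure in $\PP^n\times\mathbb A^1$. This is a complex curve of degree at most $n+h<p$ that contains $(1:\dots:1)$.

Let $\zeta=e^{2\pi i/p}$. The substitution $(x,\tau)\mapsto(\zeta x,\zeta^{-j}\tau)$ is an automorphism of $L$, and it multiplies $y_a$ by $\zeta^a$. By uniqueness again, $X_0$ is invariant under the map $(y_a)\mapsto(\zeta^ay_a)$, which has order $p$. Since $X_0$ has fewer than $p$ components, each of them is invariant. A component through $(1:\dots:1)$ therefore spans $\PP^n$. Let $e\le n+h$ be its degree and let $\tilde X$ be its normalization. As $e<2n$, the theorems of Clifford and Riemann--Roch bound the genus of $\tilde X$ by $g\le e-n\le h<(p-1)/2$.

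The divisor of $y_a$ on $\tilde X$ is invariant and has degree less than $p$, so it is supported on fixed points. Since the ratios of the $y_a$ are nonconstant, the number $f$ of fixed points is at least $2$. If $g'$ is the genus of the quotient curve, the Riemann--Hurwitz formula reads $2g=2pg'+(f-2)(p-1)$. Hence $f=2$ and $g=0$.

Choose a coordinate $z$ on $\tilde X$ in which the action is $z\mapsto\zeta^bz$. Then each $y_a$ is a constant times $z^{e_a}$, with $0\le e_a\le e$. Comparing the two descriptions of the action, we find that $a-be_a$ is constant modulo $p$.
\end{proof}

\begin{corollary}\label{cor:runs}
Let $A,B\subseteq\Zp$ with $|B|\ge|A|$, let $g\ne0$, and let $r_0,r_1\in[-1,|A|-5]$ be integers. Suppose that
\[
|2A+\{0,g\}|\le2|A|+r_0\quad\text{and}\quad|A+B+\{0,g\}|\le|A|+|B|+r_1\le p-r_1-3.
\]
Then $A$ lies in a progression of length at most $|A|+r_0+1$.
\end{corollary}

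\begin{proof}
Dilate so that $g=1$, lift $A$ and $B$ to $[0,p-1]$, and take $j=\nu=1$. Let $V$ and $V_1$ be spanned by the powers of $x$ with exponents in $A$ and in $B$, respectively. If $s$ is the least residue of $a+b$, then $x^{a+b}$ equals $x^s$ or $x^s+\tau x^{s+1}$. So $\dim V^2$ and $\dim VV_1$ are at most the sizes of the two sumsets in the statement. Apply Lemma \ref{lem:spec} with $h=r_0+1$ and $h_1=r_1+1$.
\end{proof}

In Subsection \ref{sub:large} both upper bounds will be less than $p$, so the conditions $r_0,r_1\ge-1$ will follow from the Cauchy--Davenport Theorem.

\begin{proof}[Proof of Theorem \ref{thm:allp}]
Let $k=|A|$. In case (i), Corollary \ref{cor:runs} with $B=A$ covers $A$ by a progression of length at most $k+r'+1<p/2$, as required. In the other two cases it is enough to find a space $V$ as in Lemma \ref{lem:spec} with $\dim V^2\le|2A|$. Indeed, by \eqref{eq:range} we can then take $V_1=V$ and $h=h_1=r+1$, and we have $k+r+1<p/2$.

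(ii) We may assume that $A\subseteq[0,\ell]$ with $p/2\le\ell\le k+p/4-1$. Let $\Sigma$ be the sumset of $A$ in $\Z$, and put $j=2\ell+2-2k$ and $\nu=1$. By the pigeonhole principle,
\[
\Sigma\supseteq[j,\,2k-2]\supseteq[j,\,j+2\ell-p],
\]
and $0<j<p$. There are $|\Sigma|-|2A|$ integers $i$ with $i,i+p\in\Sigma$, and they lie in $[0,2\ell-p]$. For each of them, the identity $x^{i+p}=x^i+\tau x^{i+j}$ is a linear dependence among the powers $x^s$, $s\in\Sigma$. These dependences have distinct top exponents. Hence the span $V$ of the $x^a$, $a\in A$, satisfies $\dim V^2\le|2A|$.

(iii) We may assume that $g=1$, and we take $j=1$. Lift $A$ to a periodic subset of $\Z$, and consider its maximal intervals $[a,b]$. By hypothesis there are $\nu\in[1,p-1]$, a real $\theta$ and integers $\chi(b)$ with $|\nu b/p-\theta-\chi(b)|<1/4$ for all right endpoints $b$. Let $V$ be the sum of the spaces
\[
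(1+\tau x)^{-\chi(b)}\langle x^a,\dots,x^b\rangle.
\]
Each of these depends only on the class of $[a,b]$ modulo $p$.

The sum of two maximal intervals $[a,b]$ and $[a',b']$ lies in a maximal interval $[s,b_1+b_2]$ of the lift of $2A$, where $b_1$ and $b_2$ are right endpoints. Put $\Delta=b_1+b_2-b-b'\geq 0$ and $\omega=\chi(b_1)+\chi(b_2)-\chi(b)-\chi(b')$. Then $|\omega-\nu\Delta/p|<1$, so $0\le\omega\le\Delta$. The product of the two corresponding spaces therefore lies in
\[
(1+\tau x)^{-\chi(b_1)-\chi(b_2)}\langle x^s,\dots,x^{b_1+b_2}\rangle.
\]
Summing over the maximal intervals of $2A$ gives $\dim V^2\le|2A|$.
\end{proof}

\subsection{The exact density condition for large primes}\label{sub:large}

For $X\subseteq\Zp$, put $\partial_X(x)=|X\setminus(X+x)|$. This function is even and subadditive, and it is unchanged if $X$ is replaced by $\overline X$ or by $-X$. We use the same notation on $\T=\mathbb R/\Z$, where $|\cdot|$ denotes measure. We shall use Kemperman's transform in the following form:
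\begin{equation}\label{eq:kemp}
0\notin A+B+D\quad\Longrightarrow\quad0\notin A+\big(B\cap(B-x)\big)+\big(D\cup(D+x)\big).
\end{equation}

Corollary \ref{cor:runs} needs some room in the density condition, and Theorem \ref{thm:main} provides none. The plan is to create room by means of \eqref{eq:kemp}. This fails only when $A$ is close to a union of two intervals, and that case can be treated directly. Shrinking a summand by such transforms, so as to produce many almost-periods, is an idea from the study of sumsets in connected groups \cite{Kn,Tao}. Step A below is close to Case 1 in the proof of \cite[Theorem 2.1]{CGG}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that for some $\varepsilon$ there is a sequence of counterexamples $A$ with $p\to\infty$. We pass to subsequences freely, and $\Omega(p)$ denotes a quantity that is at least a positive constant times $p$. Put $k=|A|$, $C=\overline{-2A}$ and $c=|C|$. Then
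\[
0\notin2A+C,\qquad p=2k+c+r,\qquad r\le\min\{k,c\}-4.
\]
By the theorems of Green--Ruzsa and Serra--Z\'emor quoted in the introduction, $r=\Omega(p)$. So we may assume that $(k,r,c)/p\to(\alpha,\beta,\gamma)$, where $0<\beta<\alpha$ and $\beta\le\gamma$. Put $\eta_0=(\alpha-\beta)/10$. Since $\alpha+\beta\le1/2$, we have $\beta+5\eta_0\le1/4$. Theorem \ref{thm:allp}(ii) then shows that
\begin{equation}\label{eq:noAP}
A\text{ lies in no progression of length at most }k+r+3\eta_0p.
\end{equation}

Call a sequence of pairs $X\subseteq A$, $Y\subseteq\Zp$ \emph{strict} if
\begin{gather*}
0\notin A+X+Y,\qquad|X|\ge k-\eta_0p,\qquad|Y|\ge c-\eta_0p,\\
\Delta:=|X+Y|-|X|-|Y|\le\min\{|X|,|Y|\}-\Omega(p).
\end{gather*}

\subsection*{Step A} \emph{No strict pair has either of the following properties:}
\begin{enumerate}[\upshape(a)]
\item \emph{$X$ lies in a progression of length at most $k+r+2\eta_0p$;}
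\item \emph{$\partial_C(g)+\partial_Y(g)=o(p)$ for some $g\ne0$.}
\end{enumerate}

Assume (a), with difference $1$, and lift $X$ to an interval of integers of that length. This length is at most $2|X|-2$, so the lift contains two consecutive integers. Since $2(k+r)\le p$, its sumset has size at most $|2A|+4\eta_0p\le3|X|-4$. By Theorem \ref{thm:Z}, the set $2X$ contains an interval of length $2|X|-1$. So $Y$ lies in an interval of length $p-2|X|+1$, and $X+Y$ is rectifiable. By Theorem \ref{thm:Z} again, $X+Y$ contains an interval of length $|X|+|Y|-1$. As $-A$ misses this interval, $A$ lies in an interval of length at most $k+r+2\eta_0p+1$. This contradicts \eqref{eq:noAP}.

Now assume (b), and let $B=\overline{-(X+Y)}\supseteq A$. Then
\[
|2X+\{0,g\}|\le|2A|+o(p),\qquad|X+B+\{0,g\}|\le p-|Y|+o(p)=|X|+|B|+\Delta+o(p).
\]
Corollary \ref{cor:runs} applies to $X$ and $B$. It covers $X$ by a progression of length at most $|2A|-|X|+o(p)$, so (a) holds. This completes Step A.

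\subsection*{Step B} \emph{There are $g\ne0$ and sets $A_1,C_1$ with $0\notin2A_1+C_1$ and $\partial_{C_1}(g)=o(p)$ which contain all but $o(p)$ elements of $A+\{0,g\}$ and of $C+\{0,g\}$, respectively.}

\smallskip
Write $\widehat A(\xi)=\sum_{a\in A}e^{2\pi ia\xi/p}$. There are at most $\theta^{-2}$ frequencies with $|\widehat A(\xi)|\ge\theta p$. If $\theta\to0$ slowly enough, Dirichlet's theorem gives $g\ne0$ with $\|g\xi/p\|=o(1)$ uniformly over these frequencies. By Fourier inversion and Parseval's identity, for each fixed $i$ the number of representations of $ig$ in $A+A+C$ differs by $o(p^2)$ from that of $0$, which is zero.

So, if $H\to\infty$ slowly enough, the sets $A^*=A+\{0,g,\dots,Hg\}$ and $C^*=C+\{0,g,\dots,Hg\}$ give only $o(p^2)$ representations of $0$ in $A^*+A^*+C^*$. Moreover $\partial_{C^*}(g)\le p/H$. By Green's removal lemma \cite{Gre}, all these representations can be destroyed by deleting $o(p)$ elements from each set. This proves Step B.

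\medskip\noindent\textbf{Case 1:} $\partial_A(g)+\partial_C(g)=\Omega(p)$.

\smallskip
Here $|A_1|+|C_1|\ge k+c+\Omega(p)$, so
\[
|2A_1+\{0,g\}|\le p-|C_1|+o(p)=2|A_1|+r_0\quad\text{with}\quad r_0\le r-\Omega(p).
\]
Corollary \ref{cor:runs}, with both sets equal to $A_1$, covers $A_1$ by a progression of length at most $p-|A_1|-|C_1|+o(p)\le k+r$.

If $\partial_A(g)=\Omega(p)$, take $X=A\cap A_1$ and $Y=C\cap C_1$. Then $|X+Y|\le p-|A_1|\le p-k-\Omega(p)$. If $\partial_A(g)=o(p)$, take $X=A_1\cap A\cap(A-g)$ and $Y=C\cup(C+g)$. Then $|Y|\ge c+\Omega(p)$, and $|X+Y|\le p-k$ by \eqref{eq:kemp}. Either way $\Delta\le r-\Omega(p)$, so we have a strict pair with property (a). This contradicts Step A.

\medskip\noindent\textbf{Case 2:} $\partial_A(g)+\partial_C(g)=o(p)$.

\smallskip
Let $\partial_A(x)\le\eta_0p$, and put $X=A\cap(A-x)$ and $Y=C\cup(C+x)$. By \eqref{eq:kemp} we have $\Delta\le r+\partial_A(x)-\partial_C(x)\le|X|-\Omega(p)$. This pair has property (b), so it is not strict along any subsequence. Hence $\Delta\ge|Y|-o(p)$, which gives
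\begin{equation}\label{eq:half}
c-r+2\partial_C(x)\le\partial_A(x)+o(p)\quad\text{uniformly for }\partial_A(x)\le\eta_0p.
\end{equation}
Taking $x=0$, we find that $\beta=\gamma$, and so $\alpha+\gamma=1/2$ and $\gamma<1/4$.

\subsection*{Step C} \emph{Let $M$ be a large fixed integer and let $\eta=\gamma/M$. Then there is a symmetric set $E\ni0$ with}
\begin{equation}\label{eq:E}
|E|\ge2\eta p-o(p)\quad\text{and}\quad\partial_A(x)\le2\eta p+o(p)\ \text{ for all }x\in E.
\end{equation}

Starting from $(B_0,D_0)=(A,C)$, we construct pairs $(B_i,D_i)$ for $0\le i\le M-1$, with $0\notin A+B_i+D_i$ and
\[
|B_i|\ge(\alpha+2i\eta)p-o(p),\qquad|D_i|=(\gamma-i\eta)p+o(p),\qquad\partial_{D_i}(g)=o(p).
\]
Let $i\le M-2$. The mean value of $\partial_{D_i}$ is $|D_i|(1-|D_i|/p)>\eta p$, and its values at consecutive multiples of $g$ differ by $o(p)$. So there is an $x$ with $\partial_{D_i}(x)=\eta p+o(p)$.

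We claim that $\partial_{B_i}(x)\ge2\eta p-o(p)$. For $i=0$ this follows from \eqref{eq:half}. Suppose that it fails for some $i\ge1$, and put $B=B_i\cap(B_i-x)$ and $D=D_i\cup(D_i+x)$. Then
\[
|B|\ge(\alpha+2(i-1)\eta)p+\Omega(p)\ge k,\qquad|D|=(\gamma-(i-1)\eta)p+o(p).
\]
By \eqref{eq:kemp} we have $|A+B+\{0,g\}|\le p-|D|+o(p)=k+|B|+r_1$, where $r_1\le|D|-\Omega(p)$. Since also $|2A+\{0,g\}|=2k+r+o(p)$, Corollary \ref{cor:runs} contradicts \eqref{eq:noAP}. This proves the claim, and we can take $B_{i+1}=B_i\cup(B_i+x)$ and $D_{i+1}=D_i\cap(D_i-x)$.

The last set $D=D_{M-1}$ has size $\eta p+o(p)$, and $|A+D|\le p-|B_{M-1}|\le k+2\eta p+o(p)$. By the Cauchy--Davenport Theorem, $E=D-D$ satisfies \eqref{eq:E}.

\subsection*{Step D} \emph{After an affine change of variable, the sets $A$ and $C$ differ in $o(p)$ elements from $\{x:x/p\in U\}$ and $\{x:x/p\in U'\}$, where $U\subseteq\T$ is a union of two open arcs and $U'=(-\gamma/2,\gamma/2)$.}

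\smallskip
The implied constants in this step do not depend on $\eta$. From $0\notin2A+C$ we get $k^2c\le p\sqrt{kc}\,\max_{\xi\ne0}|\widehat A(\xi)|$. After a dilation we may therefore assume that $|\widehat A(1)|=\Omega(p)$. Since $|1-e^{2\pi ix/p}|\,|\widehat A(1)|\le2\partial_A(x)$, we can regard $E$ as a set of integers with $\ell:=\max E=O(\eta p)$.

Let $q=\gcd E$. Then $\ell/q\ge(|E|-1)/2$, so $q=O(1)$. The image of $E$ in $q\Z/\ell\Z$ is a symmetric generating set, containing $0$, whose density is bounded below. It therefore generates the group in $O(1)$ steps. As $\pm\ell\in E$, every multiple of $q$ in $[0,\ell]$ is a sum of $O(1)$ elements of $E$. Dilate by the inverse of a fixed common multiple of all possible values of $q$. By subadditivity, we obtain
\begin{equation}\label{eq:lip}
\partial_A(x)=O(\eta p)\quad\text{for }|x|\le\eta p/2,
\end{equation}
for each large $M$ and all $p$ that are large in terms of $M$.

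By \eqref{eq:lip} and the Kolmogorov--Riesz criterion, a subsequence of the sets $\bigcup_{a\in A}[\frac ap,\frac{a+1}p)$ converges in $L^1(\T)$ to a set $U$ with $\partial_U(y)=O(|y|)$. Thus $1_U$ has bounded variation, and we may take $U$ to be a union of $N$ open arcs with disjoint closures. After dilating by the order of the stabilizer of $U$, we may assume that this stabilizer is trivial. Then $\partial_U(y)=N|y|$ near $0$, and $\partial_U$ is bounded below away from $0$. For small $\eta$, it follows from \eqref{eq:E} that
\[
4\eta/N=|\{y:\partial_U(y)\le2\eta\}|\ge2\eta,
\]
so $N\le2$. By \eqref{eq:half}, the sets $C$ likewise converge along a subsequence to a set $U'$ of measure $\gamma$, with $\partial_{U'}(y)\le N|y|/2$ near $0$. Hence $N=2$ and $U'$ is a single arc, which we can centre at $0$ by translating $A$. This proves Step D.

\medskip
We can now finish Case 2. Let $X=\{a\in A:a/p\in U\}$ and $Y=\{y\in C:y/p\in U'\}$. This pair has property (b) with $g=1$, so it is not strict. Hence $|U+U'|\ge\alpha+2\gamma$, and both gaps of $U$ have length at least $\gamma$.

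Fix a compact subset of $U+U'$. By the pigeonhole principle, for large $p$ the set $X+Y$ contains every $x$ with $x/p$ in this subset. The same is true of $2X$ and $U+U$. In particular, $-U$ is disjoint from $U+U'$.

So $J=U+(-\gamma/4,\gamma/4)$ consists of two separated arcs, has measure $\alpha+\gamma=1/2$, and is disjoint from $-J$. Its four endpoints are therefore $0$, $1/2$ and $\pm z$, for some $z\in(0,1/2)$. Replacing $A$ by $-A$ if necessary, we get
\[
U=\big(\tfrac\gamma4,\ z-\tfrac\gamma4\big)\cup\big(\tfrac12+\tfrac\gamma4,\ 1-z-\tfrac\gamma4\big).
\]
Now $-(U+U')$ is exactly the complement of the closure of $U$. Thus \emph{every} $a\in A$ has $a/p$ within $o(1)$ of $U$. With $\lambda=\max\{2z,1-2z\}$, we have
\[
2\cdot U=\big(\tfrac\gamma2,\ \lambda-\tfrac\gamma2\big),\qquad U+U=\big(\tfrac\gamma2,\ \lambda-\tfrac\gamma2\big)\cup\big(\tfrac12+\tfrac\gamma2,\ 1-\tfrac\gamma2\big).
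\]

If $\lambda-\gamma\le1/2$, then $2\cdot A$ lies in an interval of length $p/2+o(p)=k+r+o(p)$, contradicting \eqref{eq:noAP}. Otherwise $U+U=(\frac\gamma2,1-\frac\gamma2)$, so all of $C$ lies in an interval of length $\gamma p+o(p)$. The set $A$ misses an interval of length $\frac{1-\alpha}2p-o(p)=(\frac\alpha2+\gamma)p-o(p)$, so $A+C$ is rectifiable. We have $|A+C|\le p-k=k+c+r$ and $r\le\min\{k,c\}-4$. Theorem \ref{thm:Z} therefore covers $A$ by a progression of length at most $k+r+1$. This again contradicts \eqref{eq:noAP}, and the proof is complete.
\end{proof}

\section{Bounds for $m$-sum-free sets}\label{sec:msf}

\subsection{Lower bound for $d_m$}\label{sub:lb}

The construction in \cite{CGG} amounts to confining the pair $(x,mx)$ to a rectangle in $\T^2$. We use a trapezoid instead, and remove the resulting solutions by a condition on $m^2x$.

\begin{proof}[Proof of Theorem \ref{thm:lb}]
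Put $\ell=\frac{11}{48}$, $H=1-2\ell$ and $\delta=\frac1{12}$. Let $Q\subseteq\T^2$ be the image of the trapezoid
\[
\{(s,\,2\ell+y):0\le y\le H,\ \ 0\le s\le\ell+\delta y/H\},
\]
and let $A_m=\{x\in\T:(x,mx)\in Q,\ (mx,m^2x)\notin Q+Q\}$. If $x_1+x_2=mx_3$ with $x_1,x_2\in A_m$, then $(mx_3,m^2x_3)\in Q+Q$, so $x_3\notin A_m$. Thus $A_m$ is an $m$-sum-free finite union of intervals, and $d_m\ge|A_m|$.

As $m\to\infty$, the triple $(x,mx,m^2x)$ equidistributes in $\T^3$. The slice of $Q+Q$ with first coordinate $2\ell+y$ has measure at most $2H(1-\frac y{2\delta})$ for $0\le y\le2\delta$, and it is empty for $2\delta<y<H$. Hence
\begin{align*}
\lim_{m\to\infty}|A_m|&\ge|Q|-\int_0^{2\delta}\Big(\ell+\frac{\delta y}H\Big)\,2H\Big(1-\frac y{2\delta}\Big)\,dy\\
&=H\ell+\frac{H\delta}2-2H\ell\delta-\frac43\delta^3=\frac18+\frac5{20736}.\qedhere
\end{align*}
\end{proof}

\subsection{The sharp uniform upper bound}\label{sub:ub}

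\begin{proof}[Proof of Theorem \ref{thm:ub}]
The integers in $(0,p/4)$ give no solution to $x+y+2z\equiv0\bmod p$. Hence $d_{p-2}(\Zp)\ge1/4-o(1)$.

Conversely, fix $\varepsilon>0$, let $p$ be large, and let $m\ne0$. Suppose that $A$ is $m$-sum-free, with $k=|A|\ge(\frac14+\varepsilon)p$. The set $2A$ is disjoint from $m\cdot A$, so $|2A|=2k+r\le p-k$. This gives $r\le k-4\varepsilon p$ and $|2A|\le p-r-4$, and so Theorem \ref{thm:main} applies. Dilate so that $P_A$ and $P_{2A}$ are intervals. Then $A\subseteq P_A$ and $m\cdot A\subseteq\overline{P_{2A}}$ both lie in intervals of length at most
\[
p-2k+1<\min\{p/2,\ 2k-1\}.
\]

Lift these two intervals to $\Z$. The pairs $(a,ma)$, $a\in A$, then form a set of $k$ points in $\Z^2$ whose sumset has size $|2A|\le3k-4$. By Freiman's lemma \cite[Lemma 5.13]{TV}, a planar set of $k$ non-collinear points has at least $3k-3$ sums. So our points lie on a line. Each of the two coordinates takes two consecutive values, so the slope of this line is $\pm1$. Therefore $m\equiv\pm1\bmod p$.
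\end{proof}

\end{document}
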